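\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\ps}{{\mathsf p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
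\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Tensor ideals of the Brauer category]{A characterisation of the
tensor ideals\\ of the Brauer category in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20G05; Secondary 18M05, 20C30}

\begin{abstract}
We classify the thick tensor ideals of the Brauer category in odd
characteristic. The non-zero prime ideals correspond to semisimple
orthogonal objects of the higher Verlinde categories, the cells
correspond to an explicit subset of these, and every ideal is finitely
generated. The same method classifies the thick tensor ideals of
tilting modules for $\GL_n$, $\Sp_{2n}$ and $\SO_{2n+1}$, for every
rank and every odd prime.
\end{abstract}

\maketitle

\section{Introduction}

The Brauer algebra $B_r(\delta)$ describes the endomorphisms of the
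$r$th tensor power of an orthogonal or symplectic space
\cite{brauer}. As $r$ varies these algebras form a tensor category
$\cB(\delta)$, whose indecomposable objects correspond to their
indecomposable projective modules. There are two basic ways of
grouping these objects. The blocks record which of them are connected
by homomorphisms. The cells record which can be obtained from one
another by inducing along the tower and taking summands, and to know
this is to know the thick tensor ideals of $\cB(\delta)$.

In characteristic zero both are understood. Cox, De Visscher and Martin
determined the blocks \cite{cdm}, and identified them with orbits of a
Weyl group of type $D$ \cite{cdm2}. Comes and Heidersdorf \cite{ch}
showed that the thick ideals form a single chain, indexed by
orthosymplectic supergroups, and Coulembier \cite{co} extended this to
ideals of morphisms.

In characteristic $p$ the blocks lie in orbits of the affine Weyl group
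\cite{cdm2}, and King \cite{king} proved that they fill these orbits in
the limit. Donkin and Tange \cite{dt} related the decomposition numbers
to tilting modules for classical groups, whose characters are given by
$p$-Kazhdan--Lusztig polynomials \cite{rw}. For the connection with
$\imath$quantum groups see \cite{bsw}.

Much less has been known about cells, even for the tilting modules of a
single group. For quantum groups Ostrik \cite{ostrik} reduced the
problem to Kazhdan--Lusztig cells. The modular problem was taken up by
Andersen \cite{andersen}, and Achar, Hardesty and Riche \cite{ahr}
proposed an answer in terms of nilpotent orbits and their centralisers.
The proof of Humphreys' conjecture for $p$ greater than the Coxeter
number \cite{ah} supplies the nilpotent orbit attached to a tilting
module. However, we know of complete lists of ideals only in very small
rank. The Brauer category involves groups of all ranks for one fixed
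prime, so no assumption that $p$ is large can be made.

In this paper we will determine the cells of $\cB(\delta)$ for every odd
$p$. Only $\delta\in\FF_p$ is of interest. Consider sequences
$w=(w_0,w_1,\ldots)$ of integers between $1$ and $p$, almost all equal
to $1$, with $w_0<p$ and with an even number of even entries. We show in
Theorem \ref{main} that \emph{the cells are in bijection with the finite
collections of such sequences in which none is used more than twice and
$\sum_w\prod_jw_j\equiv\delta\pmod p$}. Each collection determines an
explicit multiset of complex roots of unity, and an object generates the
corresponding cell precisely when its character is non-zero there.

We deduce that every thick ideal is finitely generated, and that the
non-zero prime ideals are in bijection with the semisimple orthogonal
objects of dimension $\delta$ in the higher Verlinde categories of
\cite{beo,co2}. We also obtain the corresponding classification for
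tilting modules of $\GL_n$, $\Sp_{2n}$ and $\SO_{2n+1}$. Our results
concern ideals of objects, not of morphisms, and the order on cells is
given by a character criterion rather than by a closed combinatorial
rule.

The proof needs no knowledge of $p$-Kazhdan--Lusztig polynomials. A
Perron--Frobenius argument attaches to each cell a point of a complex
torus at which all tilting characters are non-negative. (This step
combines ideas of Kildetoft and Mazorchuk \cite{km} and of Kerov and
Vershik \cite{kv}.) We then find all such points by a Frobenius descent
on the abacus. The invariant form imposes a further parity condition,
which we derive from the linkage principle. We use the latter for the
symplectic group, where it is the Schur--Weyl counterpart of the affine
Weyl group condition in \cite{cdm2}.

Section \ref{brauer} reviews the Brauer category and attaches points to
cells. In Section \ref{words} we construct our candidate ideals. Section
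\ref{abacus} evaluates certain tilting characters using the abacus, and
this is applied in Section \ref{positive} to describe the non-negative
points. The parity condition is proved in Section \ref{parity}. The
classification is carried out in Section \ref{ideals} for the Brauer
category, and in Section \ref{groups} for the classical groups.

\section{The Brauer category}\label{brauer}

Throughout, $k$ is an algebraically closed field of characteristic
$p>2$. For $\delta\in k$ consider the category with objects
$U^{\otimes r}$, whose morphisms are linear combinations of Brauer
diagrams, with closed loops evaluated as $\delta$. We write
$\cB(\delta)$ for its closure under direct sums and summands. This is a
rigid symmetric Krull--Schmidt category, and
$\End(U^{\otimes r})=B_r(\delta)$.

Let $V$ be a module for an algebraic group, with a non-degenerate
invariant symmetric form and with $\dim V=\delta$ in $k$. Then
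$U\mapsto V$ defines a symmetric monoidal functor. For the natural module
of $\SO_N$ with $N$ odd, this functor is surjective on
$\Hom(U^{\otimes r},U^{\otimes r'})$ whenever $r\equiv r'\pmod 2$, and is
injective on $B_r(\delta)$ if $N>2r$ \cite{dcp,dh}.

By an \emph{ideal} we will always mean a class of objects closed under
sums, summands, and tensoring with arbitrary objects. A proper ideal is
\emph{prime} if its complement is closed under tensor products. We write
$\langle R\rangle$ for the ideal generated by $R$, and say that two
indecomposable objects lie in the same \emph{cell} if they generate the
same ideal. For $R$ indecomposable,
$$K_R=\{R':R\notin\langle R'\rangle\}$$
is the largest ideal not containing $R$, and it determines the cell of
$R$. We use the same terms for the category $\Tilt(G)$ of tilting modules
for a connected reductive group $G$. Any morphism $R'\otimes Y\to R$
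factors through evaluation, and so in any rigid category
\begin{equation}\label{intrinsic}
R\text{ is a summand of }R'\otimes Y\ \Longrightarrow\
R\text{ is a summand of }R'\otimes R'^*\otimes R.
\end{equation}

The Gram determinant of $\Hom(U^{\otimes 2r},1)$ is a product of factors
$\delta+c$ with $c\in\ZZ$ \cite{hw}. Hence if $\delta\notin\FF_p$ every
non-zero morphism to $1$ splits, and there are no non-trivial ideals. We
therefore assume that $\delta\in\FF_p$.

We write $s_\lambda$ for the Schur functions and $\ps_l$ for the power
sums. Formal characters are Laurent polynomials, and we will freely
evaluate them at complex points. We need the following standard facts,
for which see \cite{don}, \cite[Chapter 4]{donbook} and
\cite[II.3, II.10, II.E]{jan}.

\begin{enumerate}
\item[(T1)] For each partition $\lambda$ there is a symmetric function
$\tau_\lambda$ which in $n$ variables is the character of the tilting
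module $T(\lambda)$ for $\GL_n$, or is zero if $\lambda$ has more than
$n$ parts. It is the sum of $s_\lambda$ and of certain $s_\eta$, where
$\eta\lhd\lambda$ has the same $p$-core as $\lambda$. The $\tau_\lambda$
with $\lambda$ $p$-regular are the characters of the modules
$eV^{\otimes r}$, for primitive idempotents $e\in k\Sigma_r$. They span
$\QQ[\ps_l:p\nmid l]$.

\item[(T2)] If $\lambda$ and $\eta$ agree after their first $m$ rows, then
deleting the later rows does not change the coefficient of $s_\eta$ in
$\tau_\lambda$.

\item[(T3)] If $\ell_\lambda$ denotes the simple polynomial character of
highest weight $\lambda$, then
$\prod_{a,b}(1+t_ay_b)=\sum_\lambda\tau_\lambda(t)\ell_{\lambda^T}(y)$.
For $\lambda$ $p$-restricted,
$\ell_{\lambda+p\mu}(y)=\ell_\lambda(y)\ell_\mu(y^p)$.

\item[(T4)] For a classical group with Steinberg module $\St$ we have
$T((p-1)\rho+p\mu)\cong\St\otimes T(\mu)^{(1)}$.

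\item[(T5)] Let $\zeta_j=\exp(\pi\sqrt{-1}/p^{j+1})$. The character of the
$\SL_2$-module $T(a)$ is positive at $\zeta_j$ if $a<p^{j+1}-1$, and zero
otherwise.
\end{enumerate}

The last of these follows by induction from Donkin's formula
$T(p-1+b+pc)\cong T(p-1+b)\otimes T(c)^{(1)}$ for $0\leq b<p$. The first
factor is $\St$ if $b=0$, and otherwise has character
$(q^b+q^{-b})\ch\St$.

\begin{lem}\label{chlem}
There is a ring homomorphism $\ch$ from the split Grothendieck ring of
$\cB(\delta)$ to $\QQ[\ps_l:p\nmid l]$ such that, under any functor
$U\mapsto V$ as above, the character of the image of $R$ is $\ch R$
evaluated at the weights of $V$. If $R$ is indecomposable then $\ch R$ is
the sum of some $\tau_\lambda$ and terms of lower degree.
\end{lem}

\begin{proof}
The quotient of $B_r(\delta)$ by the morphisms factoring through lower
tensor powers is $k\Sigma_r$. So for a primitive idempotent
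$e\in k\Sigma_r$, the object $eU^{\otimes r}$ has exactly one
indecomposable summand not occurring in a lower power. Every
indecomposable object arises in this way from a unique conjugacy class of
idempotents. Thus the $eU^{\otimes r}$ give a basis of the Grothendieck
ring, and we send each to the corresponding $\tau_\lambda$. The remaining
claims hold on this basis by (T1).
\end{proof}

The next result turns the study of cells into a question about
characters.

\begin{prop}\label{pf}
Let $G$ be connected reductive and $T\in\Tilt(G)$ indecomposable. There
is a point $t$ of the complex maximal torus such that $\ch Y(t)\geq0$ for
all $Y\in\Tilt(G)$, with equality if and only if $Y\in K_T$.
\end{prop}

\begin{proof}
Let $c$ be the cell of $T$. Its real span is a module for the
Grothendieck ring, where we discard all summands outside $c$. Let $u$ be
the sum of the trivial module and the $T(\lambda)$, with $\lambda$ running
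over a finite set of generators of the monoid of dominant weights. Every
indecomposable tilting module is a summand of a power of $u$.

Consider the functions $\psi:c\to\RR_{\geq0}$, extended linearly, with
$\psi(T)=1$ and $\psi(uM)\leq(\dim u)\psi(M)$ for all $M\in c$. These form
a convex set, which contains $M\mapsto\dim M/\dim T$. It is compact in
the product topology, as each $M\in c$ occurs in some $u^lT$. It is
preserved by the continuous map $\psi\mapsto\psi(u\,\cdot)/\psi(uT)$. By
the Schauder--Tychonoff theorem, some $\psi$ in it satisfies
\begin{equation}\label{eigen}
\psi(u\,\cdot)=a\psi
\end{equation}
for some $a\geq1$. Any two elements of $c$ are connected by a power of
$u$, so a non-zero non-negative solution of (\ref{eigen}) is everywhere
positive.

Now take $\psi$ to be an extreme point of the compact set of non-negative
solutions of (\ref{eigen}) with $\psi(T)=1$. If $Y$ is a summand of $u^l$
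then $\psi(Y\cdot)$ and $a^l\psi-\psi(Y\cdot)$ are both non-negative
solutions. Hence $\psi(Y\cdot)=\phi(Y)\psi$ for some $\phi(Y)\geq0$. The
map $\phi$ is a homomorphism on the character ring of $G$, and so is
evaluation at some point $t$. Finally, $\phi(Y)>0$ if and only if
$Y\otimes T$ has a summand in $c$. By (\ref{intrinsic}) this happens if
and only if $T\in\langle Y\rangle$.
\end{proof}

\section{Words and their ideals}\label{words}

A \emph{word} is a sequence $w=(w_0,w_1,\ldots)$ with $1\leq w_j\leq p$
and almost all $w_j=1$. We omit the final string of $1$s, and set
$|w|=\prod_jw_j$. A word is \emph{orthogonal} if it has an even number of
even entries, and \emph{symplectic} otherwise. A \emph{configuration} is
a finite multiset $x$ of words, and has size $|x|=\sum_{w\in x}|w|$.

\begin{defn}
A configuration $x$ is \emph{admissible} if $|x|\equiv\delta\pmod p$,
every word in it has $w_0<p$, and every symplectic word has even
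multiplicity. An admissible configuration is \emph{terminal} if all of
its words are orthogonal and have multiplicity at most two.
\end{defn}

The \emph{truncation} $x|_s$ is obtained by replacing each word $w$ by
$\prod_{j\geq s}w_j$ copies of $(w_0,\ldots,w_{s-1})$. For $s\geq1$ this
preserves admissibility. A position $j$ is \emph{active} if $w_j>1$ for
some $w\in x$, and deleting the other positions leaves the
\emph{pattern} of $x$. Only finitely many patterns occur in each size.

A \emph{point} will mean a finite multiset of non-zero complex numbers.
We can evaluate symmetric functions at points, and form unions $t\cup t'$
and elementwise products $tt'$. Set
$$[i]_j=\{\zeta_j^{i-1},\zeta_j^{i-3},\ldots,\zeta_j^{1-i}\},\qquad
[i]=[i]_0,\qquad [w]=\prod_j[w_j]_j.$$
A point has \emph{shape} $x$ if it is a union of sets $z[w]$, one for each
occurrence of a word $w$ in $x$, with positive real scalars $z$. When all
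of the scalars are $1$ we denote this point by $t_x$. The greatest
argument in $[w]$ is attained once, and equals
\begin{equation}\label{extreme}
\pi\sum_j(w_j-1)p^{-j-1}<\pi w_0/p.
\end{equation}
This number determines $w$. Hence the shape and the scalars of a point are
unique if they exist.

Let $H$ be a product of copies of $\SL_2$, one for each position up to the
last active one. The $H$-module $L_w=\boxtimes_jT(w_j-1)$ is simple and
tilting, and is orthogonal or symplectic according to the type of $w$. Put
$$V_x=\bigoplus_wL_w\otimes M_w,$$
where $\dim M_w$ is the multiplicity of $w$ in $x$. Let $S$ be a torus
acting on the spaces $M_w$, and $z$ a complex point of $S$ at which all
weights are positive. The weights of $V_x$ at
$(\zeta,z)=(\zeta_0,\zeta_1,\ldots,z)$ form a point of shape $x$.

\begin{lem}\label{sl2}
If $M$ is an $H\times S$-summand of $V_x^{\otimes r}$, then
$\ch M(\zeta,z)$ is a Laurent polynomial in $z$ with non-negative
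coefficients. It is non-zero if and only if $M$ has an $H$-summand
$\boxtimes_jT(a_j)$ with $a_j<p^{j+1}-1$ for all $j$.
\end{lem}

\begin{proof}
Each $S$-weight space of $M$ is a tilting $H$-module, so we may apply
(T5).
\end{proof}

\begin{prop}\label{kx}
Let $x$ be admissible. Then $\ch R(t_x)\geq0$ for all $R\in\cB(\delta)$,
and
$$K_x=\{R:\ch R(t_x)=0\}$$
is a prime ideal. Moreover:

(i) $K_x$ is unchanged if $t_x$ is replaced by any point of shape $x$
which is stable under inversion.

(ii) For $s\geq1$ we have $K_{x|_s}\subseteq K_x$, and these ideals
contain the same summands of $U^{\otimes r}$ when $r\leq p^s$.

(iii) If $y$ is admissible with the same pattern as $x$, and each active
position of $y$ is at least the corresponding position of $x$, then
$K_y\subseteq K_x$.
\end{prop}

\begin{proof}
As $x$ is admissible we can give each $M_w$ a non-degenerate form of the
same type as $w$. Then $V_x$ is orthogonal, and we have a functor
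$U\mapsto V_x$. Let $S$ be a maximal torus in the product of the isometry
groups of the $M_w$. Every inversion-stable point of shape $x$ comes from
some $z$ in $S$. So Lemmas \ref{chlem} and \ref{sl2} give non-negativity
and (i), and the objects killed by a non-negative homomorphism form a
prime ideal.

Passing to $x|_s$ amounts to omitting the conditions on $a_j$ for
$j\geq s$ in Lemma \ref{sl2}. These hold automatically when $r\leq p^s$,
because $a_j\leq r(p-1)$. Passing from $x$ to $y$ renumbers the factors of
$H$ and weakens the conditions.
\end{proof}

\begin{rem}\label{ver}
By \cite{beo} there are symmetric tensor categories
$\Ver_p\subset\Ver_{p^2}\subset\cdots$, and monoidal functors
$\Tilt(\SL_2)\to\Ver_{p^{j+1}}$ killing exactly those $T(a)$ with
$a\geq p^{j+1}-1$. Applying the $j$th functor to the $j$th factor of $H$,
the $L_w$ with $w_0<p$ give all of the simple objects of the union
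$\Ver_{p^\infty}$. Thus the admissible configurations label the semisimple
orthogonal objects of dimension $\delta$ in $\Ver_{p^\infty}$, and $K_x$
consists of the objects killed by the associated functor
$\cB(\delta)\to\Ver_{p^\infty}$. We will not use this in the proofs.
\end{rem}

\section{Abacus notation and values of characters}\label{abacus}

Let $\cC^+$ be the real cone spanned by all of the $\tau_\lambda$, and
$\cC$ the cone spanned by those with $\lambda$ $p$-regular. Both are
closed under multiplication. Let $\Omega$ be the group of complex $p$th
roots of unity, with generator $\omega=\zeta_0^2$. By a \emph{coset} we
mean a coset of $\Omega$ in $\CC^\times$. By (T1), adding a coset to a
point does not change the value of any element of $\cC$, or of any
$\ch R$.

Let $t$ be a point of size $n$. For each coset and each $l\geq1$, consider
the set of elements of this coset with multiplicity at least $l$ in $t$.
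The non-empty sets arising are the \emph{layers} of $t$, and $t$ is their
union. Let $m_i(t)$ be the number of layers of size $i$. We define a point
$E_i(t)$ of size $m_i(t)$ by taking the number $(-1)^{i-1}\xi^p$ for each
such layer, where $\xi$ is any of its elements. Thus a layer $z[i]$
contributes $z^p$.

Let $\nu(t)=(\nu_1,\ldots,\nu_p)$, where $\nu_r$ is the number of layers
of size at least $r$. Equivalently, $\nu_r$ is the sum over all cosets of
the $r$th largest multiplicity in that coset.

We represent a partition $\lambda$ with at most $n$ parts by beads in
positions $\lambda_a+n-a$ on an abacus with runners $0,\ldots,p-1$
\cite{jk}. Its \emph{content} is the list of the numbers of beads on the
runners, and $\lambda^{(r)}$ denotes the partition read from runner $r-1$.
By (T1), all Schur functions occurring in a given $\tau_\lambda$ have the
same content. Let $\kappa(t)$ be the $p$-core of content $\nu(t)$. It
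depends only on $m_1(t),\ldots,m_{p-1}(t)$, and
$s_{\kappa(t)}=\tau_{\kappa(t)}\in\cC$.

For the rest of this section we fix $t$, write $\nu=\nu(t)$ and
$\kappa=\kappa(t)$, and work in $n$ variables. Let $\pr(g)$ be the part of
the Schur expansion of $g$ with content $\nu$. Let the layers have sizes
$i_1,i_2,\ldots$. Given variables $z_a$ and a tuple $J$ of subsets
$J_a\subseteq\ZZ/p$ with $|J_a|=i_a$, put
$$t(z,J)=\bigcup_a\{z_a\omega^\alpha:\alpha\in J_a\}.$$
We have $t=t(z^0,J^0)$, where we choose $z^0_a=z^0_b$ for layers in the
same coset. The corresponding sets $J^0_a$ and $J^0_b$ are then nested.

\begin{prop}\label{weyl}
(i) If $s_\lambda(t)\neq0$ then the content of $\lambda$, in decreasing
order, is dominated by $\nu$.

(ii) We have $s_\kappa(t)\neq0$.

(iii) If $g$ has content $\nu$ then $g(t(z,J))=s_\kappa(t(z,J))\Psi(g)$
for all $J$, where $\Psi$ is linear and
$$\Psi(s_\lambda)=\pm\prod_rs_{\lambda^{(r)}}(z_a^p:i_a\geq r).$$
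The sign is positive if the successive beads of $\lambda$ lie on the same
runners as those of $\kappa$.

(iv) There are constants $c_J>0$ such that for all symmetric $g$ we have
$$\pr(s_\kappa g)(t)=s_\kappa(t)\sum_Jc_J\,g(t(z^0,J)).$$
\end{prop}

\begin{proof}
Call the variables $y_{a,r}$, with $1\leq r\leq i_a$, and let
$\{e_j:j\in\ZZ/p\}$ be a basis of $\CC^p$. Define a linear map on
polynomials by
$$\Theta\Big(\prod y_{a,r}^{\beta_{a,r}}\Big)
=\bigotimes z_a^{\beta_{a,r}}e_{\beta_{a,r}}.$$
The value of a polynomial $F$ at $t(z,J)$ is obtained from $\Theta(F)$ by
applying functionals $e_j\mapsto\omega^{\alpha j}$. If $F$ is
antisymmetric then $\Theta(F)$ lies in
$\CC[z]\otimes\bigotimes_a\bigwedge^{i_a}\CC^p$. For $\GL_p$ this tensor
product of exterior powers has highest weight $\nu$, with weight space
spanned by $v=\bigotimes_ae_0\wedge\cdots\wedge e_{i_a-1}$. If $\Delta$ is
the Vandermonde determinant, then the weight of $\Theta(\Delta s_\lambda)$
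is the content of $\lambda$. So if this content is not dominated by $\nu$,
then $s_\lambda(t(z,J^0))$ vanishes identically in $z$. This proves (i).

Write $F^\flat$ for the coefficient of $v$ in $\Theta(F)$, and put
$$D_J=\prod_a\det(\omega^{\alpha j})_{\alpha\in J_a,\,0\leq j<i_a}\neq0.$$
The above remarks and Fourier inversion on $(\ZZ/p)^n$ give
\begin{equation}\label{fourier}
\begin{split}
(\Delta\pr g)(t(z,J))&=D_J(\Delta g)^\flat,\\
(\Delta g)^\flat&=p^{-n}\sum_J\overline{D_J}\,(\Delta g)(t(z,J)).
\end{split}
\end{equation}
For $\lambda$ of content $\nu$, the monomials contributing to
$(\Delta s_\lambda)^\flat$ assign the beads on runner $r-1$ to the
variables $y_{a,r}$. Hence
$$(\Delta s_\lambda)^\flat=\pm\prod_az_a^{\binom{i_a}2}
\prod_r(\Delta s_{\lambda^{(r)}})(z_a^p:i_a\geq r),$$
with a sign depending only on the sequence of runners. So (iii) holds with
$\Psi(g)=(\Delta g)^\flat/(\Delta s_\kappa)^\flat$. Applying
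(\ref{fourier}) to $s_\kappa g$ and to $s_\kappa$ gives (iv) as an identity
in $z$, with $c_J=p^{-n}|D_J|^2$.

Finally, the same formulae show that
$$s_\kappa(t(z,J^0))=\pm\prod_{a<b}
\frac{(z_a^p-z_b^p)^{\min(i_a,i_b)}}
{\prod_{\alpha\in J^0_a,\,\beta\in J^0_b}(z_a\omega^\alpha-z_b\omega^\beta)}.$$
For layers in different cosets the factor is non-zero at $z^0$. For layers
in the same coset we have $|J^0_a\cap J^0_b|=\min(i_a,i_b)$, so numerator
and denominator vanish to the same order along $z_a=z_b$. This proves (ii).
\end{proof}

We will also need the following extension of (T4).

\begin{prop}\label{typeone}
If $\mu$ has at most $m=m_1(t)$ parts then $\kappa+p\mu$ is $p$-regular,
and
$$\tau_{\kappa+p\mu}(t)=s_\kappa(t)\,\tau_\mu(E_1(t)).$$
\end{prop}

\begin{proof}
The first claim holds because $\kappa$ is $p$-regular. Note that the $m$
beads of $\kappa$ in the greatest positions are consecutive beads on runner
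$0$. We first show that $\Psi(\tau_{\kappa+p\mu})$ involves only those
$z_a$ with $i_a=1$, and then compute it.

\noindent{\bf Stage 1:} Let $f_j$ be the operator on Schur polynomials
which moves one bead on runner $j$ forward to the next position, in all
possible ways. On polynomials of a given content this is multiplication by
$\ps_1$ followed by projection to a content, and so it preserves the image
of $\cC$. Under $g\mapsto\Theta(\Delta g)$ it corresponds to
$\sum_az_aX_j^{(a)}$, where $X_j^{(a)}$ is the derivation
$e_j\mapsto e_{j+1}$ of the $a$th exterior power.

Apply $F_r=f_{p-1}^r\cdots f_1^rf_0^r$ to $v$. Each tensor factor receives
each $X_j$ at most once. The result has weight $\nu$, so every factor must
return to its original weight. It therefore receives all of the $X_j$ or
none. As $X_0$ kills the factors with $i_a>1$, we deduce that $F_r$
multiplies $\Psi$ by a polynomial in the $z_a$ with $i_a=1$.

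Let $g$ be obtained from $s_\kappa$ by applying $F_r$ once for each column
of $\mu$, with $r$ the length of that column. Each $f_j^r$ adds a vertical
strip of size $r$, so every partition occurring in $g$ is dominated by
$\kappa+p\mu$. This partition does occur, as we can always move the $r$
beads in the greatest positions. Hence $g$ is a positive multiple of
$\tau_{\kappa+p\mu}$ plus an element of $\cC$.

By Lemma \ref{sl2}, the value of any element of $\cC$ at
$\bigcup_az_a[i_a]$ is a polynomial with non-negative coefficients. So the
total degree of $\tau_{\kappa+p\mu}$ in the $z_a$ with $i_a>1$ is at most
that of $g$, which equals that of $s_\kappa$. Up to rescaling the variables
this point has the form $t(z,J)$, and $s_\kappa(t(z,J))$ is not identically
zero by (\ref{fourier}). By Proposition \ref{weyl}(iii), the polynomial
$\Psi(\tau_{\kappa+p\mu})$ has degree zero in these variables.

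\noindent{\bf Stage 2:} We may now put $z_a=0$ whenever $i_a>1$. This kills
$\Psi(s_\lambda)$ unless $\lambda=\kappa+p\eta$ for some $\eta$ with at most
$m$ parts, when it gives $s_\eta(z_a^p:i_a=1)$. The first $m$ rows of
$\kappa$ form a Steinberg weight for $\GL_m$. So by (T2) and (T4), the
coefficient of $s_{\kappa+p\eta}$ in $\tau_{\kappa+p\mu}$ equals that of
$s_\eta$ in $\tau_\mu$. The result follows.
\end{proof}

\section{Positive points}\label{positive}

We call a point \emph{positive} if every element of $\cC$ is real and
non-negative there, and \emph{strongly positive} if the same holds for
$\cC^+$. We will show that such points have a shape.

A set $z[i]$ with $1\leq i\leq p$ is \emph{centred} if $|\arg z|<\pi/p$. It
then consists of those $\xi$ in its coset with $|\arg\xi|<i\pi/p$, and so
centred sets in a given coset are nested. Thus if a point is a union of
centred sets and cosets, these are its layers. In particular, for a point
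$t=\bigcup z[w]$ of shape $x$ we have
\begin{equation}\label{descent}
E_i(t)=\bigcup_{w_0=i}z^p[(w_1,w_2,\ldots)].
\end{equation}

\begin{lem}\label{centred}
If $t$ is positive then each of its layers of size less than $p$ is
centred.
\end{lem}

\begin{proof}
Both $\pr(s_\kappa\ps_1^l)$ and $s_\kappa\ps_1^l-\pr(s_\kappa\ps_1^l)$ lie
in the image of $\cC$, and $s_\kappa(t)>0$. By Proposition \ref{weyl}(iv),
$$0\leq\sum_Jc_J\,\ps_1(t(z^0,J))^l\leq\ps_1(t)^l$$
for all $l$. As the $c_J$ are positive, none of the poles of the generating
function of the middle term cancel. Hence $|\ps_1(t(z^0,J))|\leq\ps_1(t)$
for every $J$.

Suppose that $\xi$ lies in a layer, and that $\xi'$ lies in the same coset
but not in this layer. Exchanging them gives
$|\ps_1(t)+\xi'-\xi|\leq\ps_1(t)$, so the real part of $\xi'$ is strictly
less than that of $\xi$. This says that the layer is centred.
\end{proof}

\begin{prop}\label{lift}
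Fix $m_1,\ldots,m_{p-1}$ and $1\leq j\leq p$. There is a linear map
$g\mapsto\hat g$ on symmetric functions such that
$$\hat g(t)=c(t)\,g(E_j(t))$$
for every positive $t$ with $m_i(t)=m_i$ for $i<p$, where $c(t)>0$ is
independent of $g$. It sends $\cC^+$ into $\cC$ if $j<p$, and into $\cC^+$
if $j=p$.
\end{prop}

\begin{proof}
\noindent\textit{Case 1:} $j<p$. For $h\in\cC$, the symmetric function
$t\mapsto h(t[j])$ lies in $\cC$. Indeed, a summand of
$(V\boxtimes T(j-1))^{\otimes r}$ for $\GL(V)\times\SL_2$ is a sum of
modules $T(\lambda)\boxtimes T(a)$ with $\lambda$ $p$-regular, and (T5)
applies. In particular $t[j]$ is positive.

The product $[i][j]$ is the union of the $[l]$ for
$l=|i-j|+1,|i-j|+3,\ldots,i+j-1$, and $[p+b]\cup[p-b]$ is a union of two
cosets. So $[i][j]$ is a union of cosets and of sets $[l]$ with $l<p$. Among
the latter $[1]$ occurs once if $i=j$, and otherwise does not occur. By
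Lemma \ref{centred} this determines the layers of $t[j]$. We see that
$E_1(t[j])=E_j(t)$, and that $\kappa=\kappa(t[j])$ depends only on $j$ and
the $m_i$. Set $\hat\tau_\mu(t)=\tau_{\kappa+p\mu}(t[j])$ if $\mu$ has at
most $m_j$ parts, and $\hat\tau_\mu=0$ otherwise. By Proposition
\ref{typeone} we may take $c(t)=s_\kappa(t[j])$.

\noindent\textit{Case 2:} $j=p$. Let $t'$ be the union of the layers of size
less than $p$, and $n'$ its size. Then $\lambda=\kappa(t')+(1^{n'})$ is a
$p$-core with exactly $n'$ parts, and
$s_\lambda(t')=s_\lambda(t)>0$ by Proposition \ref{weyl}(ii). The coset of
$\xi$ contributes $\prod_b(1+\xi^py_b^p)$ to the product in (T3), and so
$$\sum_\eta\tau_\eta(t)\ell_{\eta^T}(y)=
\Big(\sum_\eta\tau_\eta(t')\ell_{\eta^T}(y)\Big)
\Big(\sum_\mu\tau_\mu(E_p(t))\ell_{\mu^T}(y^p)\Big).$$
Compare coefficients of $\ell_{\lambda^T+p\mu^T}$. By (T3), a term in the
first bracket can contribute only if $\eta^T=\lambda^T+p\chi$ for some
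partition $\chi$. As $\eta$ must have at most $n'$ parts, $\chi$ is empty.
So we may take $\hat\tau_\mu=\tau_{(\lambda^T+p\mu^T)^T}$ and
$c(t)=s_\lambda(t')$.
\end{proof}

\begin{thm}\label{shape}
Every strongly positive point has a shape. Every positive point containing
no coset has a shape, all of whose words satisfy $w_0<p$.
\end{thm}

\begin{proof}
In either case all of the $E_j(t)$ are strongly positive, by Proposition
\ref{lift}. Suppose that each of them has a shape. Then their elements have
arguments strictly between $-\pi$ and $\pi$. By Lemma \ref{centred}, the
layers of $t$ are the sets $z[j]$, where $z$ runs over the principal $p$th
roots of the elements of $E_j(t)$. So $t$ has a shape, obtained by prefixing
$j$ to each word of $E_j(t)$.

It is therefore enough to treat strongly positive points, which we do by
induction on their size. If some layer has more than one element then all
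the $E_j(t)$ are smaller than $t$, and we are done. Otherwise all arguments
in $t$ lie strictly between $-\pi/p$ and $\pi/p$. We may then replace $t$ by
$E_1(t)$, which multiplies each argument by $p$. If this process stops we
are in the previous case. If it does not then all arguments are zero, and
$t$ has a shape consisting of copies of the word $(1)$.
\end{proof}

We will also need to recover a shape from the characters which vanish at it.
For a cone $\cQ$, write $t\preceq t'$ if every element of $\cQ$ vanishing at
$t$ also vanishes at $t'$. We consider two classes of points:

(a) positive points containing no coset, of a given size modulo $p$, with
$\cQ=\cC$;

(b) strongly positive points of a given size, with $\cQ=\cC^+$.

\begin{prop}\label{isolate}
Let $t$ be a point of shape $x$ in one of these classes, and let $s\geq1$.
There is $g\in\cQ$ with $g(t)>0$ and the following property. If $t'$ is in
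the same class and has shape $x'$, with $t\preceq t'$ and $g(t')>0$, then
$x'|_s=x|_s$.
\end{prop}

\begin{proof}
We use induction on $s$, noting that the statement for class (b) is trivial
when $s=0$. For each $j$ let $g_j\in\cC^+$ be the function for $E_j(t)$ and
$s-1$. Put $g=s_{\kappa(t)}\prod_j\hat g_j$, using the map of Proposition
\ref{lift} for the relevant $j$, and omitting $j=p$ in class (a). Then
$g\in\cQ$ and $g(t)>0$.

Suppose that $t\preceq t'$ and $g(t')>0$. Then $s_{\kappa(t)}(t')\neq0$. Also
$s_{\kappa(t')}(t')\neq0$, and hence $s_{\kappa(t')}(t)\neq0$. After adding
cosets to make the sizes equal, Proposition \ref{weyl}(i) shows that
$\nu(t)$ and $\nu(t')$ dominate each other. Thus for the original points
$m_j(t)=m_j(t')$ for $j<p$, and so also for $j=p$. Proposition \ref{lift}
now gives $E_j(t)\preceq E_j(t')$ with respect to $\cC^+$, and
$g_j(E_j(t'))>0$. We conclude by induction and (\ref{descent}).
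\end{proof}

\section{Linkage and a parity condition}\label{parity}

So far we have made no use of the invariant form. Let $G$ be $\Sp_N$, or
$\SO_N$ with $N$ odd, and let $V$ be its natural module. We identify a point
of the complex maximal torus with its multiset of $N$ eigenvalues. We call it
\emph{$G$-positive} if every summand of every $V^{\otimes r}$ has
non-negative character there. Such a point is positive, by (T1), and is
stable under inversion.

\begin{prop}\label{even}
In a $\Sp_{2n}$-positive point $t$, every element of $\Omega$ has even
multiplicity.
\end{prop}

\begin{proof}
Write $f(\xi)$ for the multiplicity of $\xi$, and suppose that $f(u)$ is odd
for some $u\in\Omega$. Now $f(1)$ is even, and every layer in $\Omega$
contains $1$ by Lemma \ref{centred}. So $r=(f(1)-f(u)+1)/2$ is a positive
integer. Let $t'$ be obtained from $t$ by replacing $2r$ copies of $1$ by $r$
copies of each of $u$ and $u^{-1}$. We will show that any summand of a tensor
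power whose character vanishes at $t$ also has character vanishing at $t'$,
and then exhibit one for which this fails.

\noindent{\bf Stage 1:} Let $A$ be the complex character ring of $\Sp_{2n}$.
It has a basis of Weyl characters $\chi_\beta$, indexed by
$\beta=\lambda+\rho$ with $\beta_1>\cdots>\beta_n>0$. Let $I_0$ be the span
of the characters of those indecomposable summands of tensor powers which
vanish at $t$. By positivity $I_0$ is stable under multiplication by $\cC$,
and hence by $\ps_l$ for $p\nmid l$. So the ideal $I=AI_0$ is obtained from
$I_0$ by multiplying by polynomials in the $\ps_{pl}$.

For an even function $\gamma:\ZZ\to\CC$ of period $p$, define
$D_\gamma\chi_\beta=\prod_a\gamma(\beta_a)\,\chi_\beta$. By the linkage
principle \cite[II.6]{jan}, the character of an indecomposable module is an
eigenvector for $D_\gamma$. By Weyl's formula, $D_\gamma$ commutes with
multiplication by $\ps_{pl}$. Therefore $D_\gamma I\subseteq I$.

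Let $\cF$ be the space of odd functions $\ZZ\to\CC$. We embed
$\bigwedge^n\cF$ in $A^*$ by letting $\phi_1\wedge\cdots\wedge\phi_n$ send
$\chi_\beta$ to $\det(\phi_a(\beta_b))$. For $\xi\in\CC^\times$, taken up to
inversion, let $\cF_\xi$ consist of the functions
$$\beta\mapsto P(\beta)\xi^\beta-P(-\beta)\xi^{-\beta}$$
with $P$ a polynomial. Let $\cU_\xi$ be the subspace where $\deg P<f(\xi)$.
By the confluent form of Weyl's formula, evaluation at $t$ spans the top
exterior power of the $n$-dimensional space $\bigoplus\cU_\xi$.

Multiplication by $\ps_l$ acts on $\bigwedge^n\cF$ as the derivation induced
by $\phi(\beta)\mapsto\phi(\beta+l)+\phi(\beta-l)$. So
$\bigotimes_\xi\bigwedge^{n_\xi}\cF_\xi$ consists of generalised eigenvectors
for $A$, belonging to the point with $n_\xi$ pairs of eigenvalues
$\xi^{\pm1}$. If a finite sum of generalised eigenvectors annihilates $I$,
then $I$ vanishes at every point where that sum has a non-zero component.

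Take $\gamma=1+\epsilon c$, where $c(\beta)=u^\beta+u^{-\beta}$. The
functional $g\mapsto(D_\gamma g)(t)$ annihilates $I$ for every $\epsilon$,
and hence so does its coefficient of $\epsilon^r$. This coefficient is
obtained by multiplying $r$ of the factors in the wedge by $c$, in all
possible ways. To reach the component at $t'$, all $r$ factors must be taken
from $\cU_1$. This has a basis of the functions $\beta^l$ with $l<f(1)$ odd,
and different choices of $r$ basis elements leave linearly independent wedges
in $\bigwedge\cF_1$. Choosing the $r$ values with $l\geq f(u)$ gives a
non-zero term, as these functions $\beta^lc$ are independent modulo $\cU_u$.
Thus the component at $t'$ is non-zero, and $I$ vanishes at $t'$.

\noindent{\bf Stage 2:} Let $Y=\{\xi\in\Omega:f(\xi)>f(u)\}$. The $|Y|+1$
largest multiplicities of $t$ in $\Omega$ have sum
$\sigma=\sum_{\xi\in Y}f(\xi)+f(u)$. In $t'$ the $|Y|+1$ elements of
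$(Y\setminus\{1\})\cup\{u,u^{-1}\}$ have total multiplicity $\sigma+1$. The
other cosets are unchanged, and so $\nu(t')$ is not dominated by $\nu(t)$. By
Proposition \ref{weyl}, the function $s_{\kappa(t')}\in\cC$ vanishes at $t$
but not at $t'$. It therefore lies in $I_0$, which contradicts Stage 1.
\end{proof}

We say that a word has the \emph{wrong type} for $G$ if it is symplectic and
$G$ is orthogonal, or the reverse. By tensoring with $\SL_2$-modules we can
extend the last result to roots of unity of higher order.

\begin{thm}\label{paritythm}
Let $t$ be $G$-positive, and let $t^0$ be the union of its layers of size
less than $p$. Then every word of the wrong type has even multiplicity in the
shape of $t^0$.
\end{thm}

\begin{proof}
The shape exists by Theorem \ref{shape}. Choose $s$ at least as large as every
active position, and put $q=\zeta_s$. Let $l$ range over the odd natural
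numbers if $G$ is orthogonal, and over the even ones (including $0$) if $G$ is
symplectic. Let $Z$ be the set of the corresponding powers $q^l$. This is a
union of cosets, and a scaled word $z[w]$ in $t^0$ meets $Z$ if and only if
$z=1$ and $w$ has the wrong type, in which case it is contained in $Z$.

The $G\times\SL_2$-module $W=V\boxtimes T(1)^{\otimes l}$ is symplectic. Any
$\Sp(W)$-summand of $W^{\otimes r}$ restricts to a sum of modules
$T\boxtimes T(a)$, where $T$ is a summand of $V^{\otimes r}$. By (T5) the
point $t\{q,q^{-1}\}^l$ is $\Sp(W)$-positive, and so each $\alpha\in\Omega$
has even multiplicity in it.

Let $f$ be the multiplicity function of $t$. Taking integral combinations of
the $(q+q^{-1})^l$, we find that $f(\alpha\xi)+f(\alpha\xi^{-1})$ is even for
all $\alpha\in\Omega$ and $\xi\in Z$. As $t$ is stable under inversion,
$f(\alpha\xi)\equiv f(\alpha^{-1}\xi)\pmod2$. Since $p$ is odd, this shows that
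\begin{equation}\label{periodic}
f\text{ is constant modulo }2\text{ on each coset in }Z.
\end{equation}
The same holds for $t^0$, which omits an element of every coset. So all
elements of $Z$ have even multiplicity in $t^0$.

Suppose that some word of the wrong type occurs with scalar $1$ an odd number
of times. Among such words take the one for which (\ref{extreme}) is greatest.
Its element of greatest argument then has odd multiplicity in $t^0$, which is
impossible. The remaining scalars of each word occur in inverse pairs, and the
result follows.
\end{proof}

\section{The ideals of the Brauer category in characteristic $p$}
\label{ideals}

We can now prove our main result.

\begin{thm}\label{main}
Let $p>2$ and $\delta\in\FF_p$. For each indecomposable $R\in\cB(\delta)$
there is a unique admissible configuration $x$ such that, for all objects $R'$,
$$R\in\langle R'\rangle\quad\text{if and only if}\quad\ch R'(t_x)\neq0.$$
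This defines a bijection from the cells of $\cB(\delta)$ to the terminal
configurations.
\end{thm}

\begin{proof}
The displayed condition says that $K_R=K_x$. We first show that such an $x$
exists and is unique, and then determine which configurations arise.

\noindent{\bf Stage 1:} Suppose that $R$ is a summand of $U^{\otimes r}$.
Choose an odd $N>2r$ with $N\equiv\delta\pmod p$, and let $F$ be the functor
from $\cB(\delta)$ to $\Tilt(\SO_N)$. Then $FR$ is indecomposable. Let $R'$ be
indecomposable with $FR\in\langle FR'\rangle$. By (\ref{intrinsic}), $FR$ is a
summand of $F(R'\otimes R'^*\otimes R)$. The inclusion and projection lift to
$\cB(\delta)$, since the two degrees have the same parity. Their composite is
not nilpotent, and so is invertible. Thus $R\in\langle R'\rangle$ if and only
if $FR\in\langle FR'\rangle$.

Proposition \ref{pf} now gives an $\SO_N$-positive point $t$ such that
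$K_R=\{R':\ch R'(t)=0\}$. Removing the layers of size $p$ does not affect these
values. By Theorems \ref{shape} and \ref{paritythm} it leaves an
inversion-stable point of admissible shape $x$. By Proposition \ref{kx}(i) we
have $K_R=K_x$.

\noindent{\bf Stage 2:} For admissible $x$ and $y$, the points $t_x$ and $t_y$
lie in the same class (a) of Proposition \ref{isolate}. The cone $\cC$ is
spanned by characters of objects, and so $K_x\subseteq K_y$ implies that
$t_x\preceq t_y$. If $K_x=K_y$ then that proposition gives $x|_s=y|_s$ for all
$s\geq1$. Hence
\begin{equation}\label{inject}
K_x=K_y\quad\text{only if}\quad x=y.
\end{equation}

\noindent{\bf Stage 3:} Suppose that $K_R=K_x$ with $x$ not terminal. Then $x$
contains either two copies of a symplectic word $w$, or three copies of an
orthogonal word $w$. Choose $s\geq1$ beyond all active positions, with
$p^s\geq r$. Replace these copies by the single word obtained from $w$ by
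putting $2$ (respectively $3$) in position $s$. The new word is orthogonal, so
we obtain an admissible $y\neq x$ with $y|_s=x$. By Proposition \ref{kx}(ii) we
have $K_x\subseteq K_y$ and $R\notin K_y$. The latter gives
$K_y\subseteq K_R=K_x$, contradicting (\ref{inject}).

\noindent{\bf Stage 4:} Let $x$ be terminal, and choose $s\geq1$ beyond its
active positions. Take $g\in\cC$ as in Proposition \ref{isolate} for $t_x$ and
$s$. Some $\tau_\lambda$ occurring in $g$ is non-zero at $t_x$. It is the
character of an object $P$, which must have an indecomposable summand
$R\notin K_x$. By Stage 1 we have $K_x\subseteq K_R=K_y$ for some admissible
$y$. Also $P\notin K_y$, and so $g(t_y)>0$. Therefore $y|_s=x$.

The words of $x$ are orthogonal with multiplicity at most two. So if $y\neq x$,
then both copies of some word have been replaced by a single word with one
further entry equal to $2$. This word is symplectic of multiplicity one, which
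is impossible. Hence $K_R=K_x$.
\end{proof}

Choose an object $R_x$ in the cell of each terminal $x$. We partially order the
terminal configurations by setting $x\leq y$ if $\ch R_y(t_x)\neq0$. By the
theorem this is equivalent to $R_x\in\langle R_y\rangle$, and to
$K_x\subseteq K_y$. As every ideal is determined by the cells that it contains,
we obtain

\begin{cor}\label{allideals}
The map $I\mapsto\{x:R_x\in I\}$ is a bijection from the ideals of
$\cB(\delta)$ to the downward closed sets of terminal configurations. Each $I$
is the intersection of the $K_x$ for $x$ outside this set.
\end{cor}

\begin{thm}\label{primes}
(i) Every ideal of $\cB(\delta)$ is generated by finitely many indecomposable
objects.

(ii) The map $x\mapsto K_x$ is a bijection from the admissible configurations
to the non-zero prime ideals of $\cB(\delta)$.
\end{thm}

\begin{proof}
We first show that the admissible $x$ for which $K_x$ contains a given
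indecomposable $R$ have bounded size. For a word with $w_0<p$, the sum of the
elements of $[w_0]$ is at least $1$, and the elements of
$\prod_{j>0}[w_j]_j$ have real part at least $\frac12$. Thus
$\ps_1(t_x)\geq|x|/2p$, while $|\ps_l(t_x)|\leq|x|$ for all $l$. By Lemma
\ref{chlem}, $\ch R$ is a positive multiple of some $\ps_1^r$ plus a combination
of products of fewer than $r$ power sums. So it is non-zero at $t_x$ when $|x|$
is large.

Suppose that $0\neq I_1\subset I_2\subset\cdots$ is a strictly increasing chain
of ideals. Choose indecomposables $R_l\in I_{l+1}\setminus I_l$, with
configurations $x_l$. Then $I_l\subseteq K_{x_l}$, so the $x_l$ have bounded size
and only finitely many patterns. By Dickson's lemma there are $l<l'$ such that
Proposition \ref{kx}(iii) gives $K_{x_{l'}}\subseteq K_{x_l}$. But $R_l$ lies in
$K_{x_{l'}}$ and not in $K_{x_l}$. This contradiction proves (i).

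Each $K_x$ is prime. It is non-zero, as it contains the object with character
$s_\kappa$ for any $p$-core $\kappa$ with more than $|x|$ parts. Injectivity is
(\ref{inject}). Now let $K$ be a non-zero prime, and list the indecomposables
outside $K$ as $R_1,R_2,\ldots$, allowing repetitions. Some indecomposable
summand of $R_1\otimes\cdots\otimes R_l$ lies outside $K$; let $x_l$ be its
configuration. Then $K_{x_l}$ contains $K$, but none of $R_1,\ldots,R_l$.

The $x_l$ have bounded size. Passing to a subsequence, we may assume that they
have the same pattern, and that each active position is either constant or tends
to infinity. There is then an admissible $x$ such that, for each large $s$, we
have $x_l|_s=x$ for all sufficiently large $l$. By Proposition \ref{kx}(ii), a
given object lies in $K_x$ if and only if it lies in $K_{x_l}$ for all large $l$.
Hence $K=K_x$.
\end{proof}

By Remark \ref{ver}, every non-zero prime ideal therefore consists of the objects
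killed by a functor to $\Ver_{p^\infty}$.

\begin{example}
Let $p\geq5$ and $\delta=4$. The terminal configurations of size four are
$$\{(1^a,3),(1)\}\quad\text{and}\quad\{(1^a,2,1^b,2)\}\qquad(a,b\geq0).$$
We can check this against the isogeny $\SL_2\times\SL_2\to\SO_4$. The cells for
$\SL_2$ are the sets $\{T(c):p^j-1\leq c<p^{j+1}-1\}$ for $j\geq0$, and the full
orthogonal group exchanges the two factors. So we should obtain one configuration
for each unordered pair of natural numbers. The first family corresponds to the
pairs $\{a,a\}$, and the second to the pairs $\{a,a+b+1\}$.
\end{example}

\section{Tilting modules for the classical groups}\label{groups}

Let $G$ be $\GL_N$, $\Sp_N$, or $\SO_N$ with $N$ odd. When $p$ is small compared
to $N$, many tilting modules are not summands of tensor powers of $V$. We will see
that these are accounted for by allowing words with $w_0=p$.

A configuration of size $N$ is \emph{$G$-admissible} if every word of the wrong
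type has even multiplicity; for $\GL_N$ this is no condition. For $\GL_N$ it is
\emph{$G$-terminal} if no word is repeated. For the other groups it is
\emph{$G$-terminal} if there is no word of the wrong type and all multiplicities
are at most two.

\begin{thm}\label{groupthm}
Let $p>2$. The cells of $\Tilt(G)$ are in bijection with the $G$-terminal
configurations, in such a way that the cell of $x$ lies in $\langle Y\rangle$ if
and only if $\ch Y(t_x)\neq0$. The prime ideals are in bijection with the
$G$-admissible configurations, and every ideal is finitely generated.
\end{thm}

\begin{proof}
For a tilting module $Y$ put $Y^\sharp=\St\otimes Y^{(1)}$. If $Y$ is
indecomposable then by (T4) so is $Y^\sharp$, and it is tilting with a $p$-regular
highest weight $\lambda$. (For $\GL_N$ we first twist by a power of the
determinant, which affects nothing below.) It is then a summand of the restriction
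of the $\GL_N$-module $T(\lambda)$, and so of a tensor power of $V$. Recall that
$\ch\St$ vanishes at a point precisely when some root takes a primitive $p$th root
of unity as its value there.

\noindent{\bf Stage 1:} Let $t$ be a point of the torus with $G$-admissible shape
$x$. The point $t^{1/p}$ of principal $p$th roots has the shape $x^\sharp$ obtained
by prefixing $1$ to each word. Its arguments are less than $\pi/p$ in absolute
value, so $\ch\St(t^{1/p})\neq0$, and
$$\ch Y(t)=\ch Y^\sharp(t^{1/p})\,/\ch\St(t^{1/p}).$$
By admissibility, $V_{x^\sharp}$ defines a homomorphism $H\times S\to G$ as in
Proposition \ref{kx}. So Lemma \ref{sl2} applies to the numerator and the
denominator. It follows that $\ch Y(t)\geq0$, and that
$K_x=\{Y:\ch Y(t)=0\}$ is a prime ideal depending only on $x$. It also follows that
parts (ii) and (iii) of Proposition \ref{kx} hold, where in (ii) we take $s$ large
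compared with $Y$. The case $G=\GL_N$ shows that every $t_x$ is strongly positive.

\noindent{\bf Stage 2:} Let $T$ be indecomposable. We claim that
$T\in\langle Y\rangle$ if and only if $T^\sharp\in\langle Y^\sharp\rangle$. If $T$ is
a summand of $Y\otimes M$ then $T^\sharp$ is a summand of $Y^\sharp\otimes M^{(1)}$.
If $T^\sharp$ is a summand of $Y^\sharp\otimes M$, then applying $\Hom_{G_1}(\St,-)$
and untwisting shows that $T$ is a summand of $Y\otimes M'$ for some module $M'$. In
both cases the claim follows from (\ref{intrinsic}).

Let $t$ be the point given by Proposition \ref{pf} for $T^\sharp$. Then
$\ch\St(t)\neq0$. For $\GL_N$ and $\Sp_N$ every ratio of distinct eigenvalues is the
value of a root, so all layers of $t$ have size one. For $\SO_N$ the only other
possibility is a coset meeting $t$ in just two eigenvalues $\xi^{\pm1}$, each of
multiplicity one, with $\xi\in-\Omega$. This is excluded by (\ref{periodic}). By
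Theorems \ref{shape} and \ref{paritythm}, the point $t$ has shape $x^\sharp$ for some
$G$-admissible $x$. By the claim and Stage 1 we have $K_T=K_x$.

\noindent{\bf Stage 3:} The exterior powers of $V$ are tilting for $G$, as $p$ is odd.
Hence every $\tau_\lambda$ restricts to the character of a tilting $G$-module. We may
therefore repeat Stages 2--4 of the proof of Theorem \ref{main}, using class (b) of
Proposition \ref{isolate}. For $\Sp_N$ the two types of word exchange roles. For
$\GL_N$ we merge two copies of a repeated word in Stage 3, and in Stage 4 the equality
$y|_s=x$ gives $y=x$ at once. The proof of Theorem \ref{primes} also applies, with no
need to bound the sizes. It now includes the zero ideal, which corresponds to $N$
copies of the word $(1)$.
\end{proof}

\begin{example}
Let $p\geq5$. The cells for $\GL_3$ are labelled by $\{(1^a,3)\}$ and
$\{(1^a,2),(1)\}$ with $a\geq0$. Those for $\Sp_4$ are labelled by $\{(1^a,4)\}$ and
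$\{(1^a,2),(1^b,2)\}$ with $0\leq a\leq b$.

In general $x|_1$ is the Jordan type of a nilpotent element of the Lie algebra whose
$p$th power is zero. The remaining entries of the words form configurations for the
factors of its reductive centraliser. So the answer has a recursive form of the kind
anticipated in \cite{ahr}, and this form persists for primes below the Coxeter number.
\end{example}

\end{document}
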